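\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the phase diagram of the hard-core lattice gas\\ on the triangular lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the hard-core gas on the triangular lattice has a unique periodic Gibbs measure at every activity below $(11+5\sqrt5)/2$, and exactly three periodic phases at every activity above this value. Along the way we obtain a uniform spectral gap for the transfer matrix, and a proof of Baxter's formula for the pressure which needs no analyticity assumption. The method adapts a maximum modulus argument used by Boulton, Levitin and Marletta \cite{BLM} for a non-self-adjoint Sturm--Liouville problem.
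\end{abstract}

\section{The model and its transfer matrices}\label{s:1}

Regard $\Z^2$ as the triangular lattice, in which two sites are neighbours when they differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,1)$. A \emph{configuration} $\eta$ is a set of occupied sites, no two of which are neighbours. In the hard-core gas of activity $z>0$, also called the hard hexagon model, $\eta$ has weight $z^{|\eta|}$. The pressure is
\[
P(z)=\lim_{n\to\infty}n^{-2}\log\sum_{\eta\subset\{1,\dots,n\}^2}z^{|\eta|}.
\]
A probability measure on configurations is a \emph{Gibbs measure} if its conditional law in each finite set, given the exterior, is proportional to $z^{|\eta|}$ on the compatible configurations. It is \emph{periodic} if it is invariant under a subgroup of $\Z^2$ of finite index. The problem is to find these measures for a given $z$.

The expected answer comes from the work of Baxter \cite{Bax80}, \cite[Chapter 14]{BaxBook}: there should be one fluid phase below, and three crystalline phases above, the activity
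\[
z_c=\tfrac12(11+5\sqrt5)=11.09\dots
\]
Baxter computed $P(z)$ under analyticity assumptions on infinite-volume quantities. Baxter and Pearce \cite{BP} found an exact functional equation for the transfer matrix. They solved it for the leading eigenvalues, taking the location of their zeros from the limits of small and large activity; see also \cite{KP}. Rigorous statements about Gibbs measures have been confined to the two ends of the range. Uniqueness is known for $z<0.96$ \cite{SSSY}, and crystalline order for sufficiently large $z$ \cite{HP,MSS}. We know of no earlier proof even that there is a single threshold, and on some graphs there is not \cite{BHW}. For rigorous treatments of other solvable models see \cite{DGHMT,GGKS}.

Our aim is to prove the expected answer for every $z\ne z_c$. Theorem \ref{t:final} states that the periodic Gibbs measure is unique for $z<z_c$, and that for $z>z_c$ the periodic Gibbs measures are the mixtures of three mutually singular ones. We also prove that $z_c$ is the only singularity of $P$ (Corollary \ref{c:pressure}). We make no claim about Gibbs measures at $z=z_c$, or about non-periodic ones.

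The main idea is taken from \cite{BLM}. There the eigenvalue condition involves the quotient of an analytic function by a reflected copy of itself. Symmetry makes this quotient unimodular on the boundary of a sector. The Phragm\'en--Lindel\"of principle, or a comparison of the factors belonging to its zeros, then makes its modulus strictly less than one inside. (A related comparison appears in \cite[Appendix B]{DDT}.) We shall find the same kind of quotient in every limit of normalised transfer matrix eigenvalues. Thus we need not know where the zeros of an eigenvalue are: if there is one in the relevant strip, the eigenvalue loses a definite factor.

The rest of this section sets out the transfer matrices and their symmetries. Section \ref{s:2} treats an explicitly solvable model equation, Section \ref{s:3} the spectrum, and Section \ref{s:4} the Gibbs measures. Appendices \ref{a:asym} and \ref{a:fe} contain two computations.

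A \emph{row} is an element $a\in\{0,1\}^{\Z_N}$ with $a_ja_{j+1}=0$ for all $j$, and $|a|=\sum a_j$. The transfer matrix of the cylinder $\Z_N\times\Z$ is
\[
K_N(a,a')=z^{(|a|+|a'|)/2}\prod_j(1-a_ja'_j)(1-a_ja'_{j+1}).
\]
Emptying one column costs a bounded factor per row. Hence the Perron eigenvalue $\Lambda_0$ of $K_N$ satisfies $N^{-1}\log\Lambda_0\to P(z)$.

For $-1<p<1$ put
\[
\theta(u)=\sin u\prod_{n\ge1}(1-2p^n\cos2u+p^{2n}),\qquad \lambda=\frac\pi5,\qquad s_k=\theta(k\lambda),\qquad\sigma=\frac{s_2}{s_1},
\]
and parametrise the activity by $z=\sigma^5$. Then $p=0$ gives $z=z_c$. Expanding $\log\sigma$ and using an identity of Ramanujan \cite{Bailey}, in which $(\frac k5)$ is the Legendre symbol, we get
\be\label{e:mono}
\frac{d\log z}{dp}=5\sqrt5\sum_{k\ge1}\Big(\frac k5\Big)\frac{p^{k-1}}{(1-p^k)^2}=5\sqrt5\prod_{n\ge1}\frac{(1-p^{5n})^5}{1-p^n}>0 .
\ee
By Lemma \ref{l:asym}, $p\mapsto z$ is therefore an analytic diffeomorphism of $(-1,1)$ onto $(0,\infty)$. From now on $p\ne0$, and we define $\epsilon=\pm1$ and $L>0$ by $p=\epsilon e^{-2\lambda L}$.

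Write $[k]=\theta(u+k\lambda)$, so that $[k+5]=-[k]$. Baxter's face weights $W(n_1,n_2,n_3,n_4\,|\,u)$ are
\begin{gather*}
W(0,0,0,0)=\frac{[2]}{s_2},\qquad W(1,0,1,0)=\frac{[1]}{s_1},\qquad W(0,1,0,1)=\frac{[3]}{s_2},\\
W(1,0,0,0)=W(0,0,1,0)=\frac{[4]}{s_1},\qquad W(0,1,0,0)=W(0,0,0,1)=\frac{[0]}{\sqrt{s_1s_2}},
\end{gather*}
all others being zero. Given shifts $u_1,\dots,u_N$, define
\[
V(u)_{a,a'}=\prod_jW(a_j,a_{j+1},a'_{j+1},a'_j\,|\,u+u_j),\qquad T(u)=V(u)\prod_j\alpha(u+u_j),
\]
where $\alpha(u)=-s_1[2]/([1][3])$. We quote one algebraic fact: these weights satisfy the star--triangle relation, so for fixed shifts the matrices $V(u)$, $u\in\C$, commute \cite{BaxBook,ABF}. The Baxter--Pearce equation is
\be\label{e:BP}
T(u)T(u+\lambda)=I+T(u+3\lambda).
\ee
It is verified for arbitrary shifts in Appendix \ref{a:fe}.

The matrix $T$ has period $\pi$. Each weight is a constant multiple of $\theta(u-3\lambda+2\lambda m)$, where $m=n_1+n_3-n_2-n_4$. If $e^{2iu_*}=p$, then $\theta(u+u_*)$ is a constant multiple of $e^{-2iu}\theta(u)$, so translation by $u_*$ multiplies $\alpha W$ by $e^{-4i\lambda m}$. These factors cancel along a row, and so $T$ also has period $u_*$.

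Except in Lemma \ref{l:HS} and Appendix \ref{a:fe}, all the shifts are zero. Inspection of the weights then gives
\be\label{e:special}
V(\lambda-u)=V(u)^{\mathsf T},\qquad\alpha(\lambda-u)=\alpha(u),\qquad V(-\lambda)_{a,a'}=\sigma^{-N}(-1)^{|a|+|a'|}K_N(a,a').
\ee
So the $V(u)$ form a commuting family of normal matrices, and $K_N$ is normal. Each eigenvalue $\Lambda$ of $K_N$ comes from a common eigenvector of this family. Denote the corresponding eigenvalue of $T(u)$ by the same symbol, and set
\[
Y_\pm(x)=T\big(\lambda(x+\tfrac12\mp\tfrac54)\big).
\]
The preceding identities become
\begin{gather}
Y_\pm(x-\tfrac12)Y_\pm(x+\tfrac12)=1+Y_\mp(x),\label{e:Y}\\
Y_\pm(x+\tfrac52)=Y_\mp(x),\qquad Y_\pm(x+iL)=Y_{\pm\epsilon}(x),\qquad\overline{Y_+(x)}=Y_-(-\bar x).\label{e:Ysym}
\end{gather}
All poles of $Y_\pm$ have real part in $\{\frac14,-\frac14\}+\frac52\Z$. In $|\Re x|<\frac54$ they lie among the points $\mp\frac14\epsilon^n+inL$, $n\in\Z$, and have order at most $N$. The number $\Lambda$ is encoded in the leading Laurent coefficient of $Y_+$ at $-\frac14$.

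\section{A model equation}\label{s:2}

We first omit the constant term in \eqref{e:Y}, and study
\be\label{e:model}
\Psi_\pm(x-\tfrac12)\Psi_\pm(x+\tfrac12)=\Psi_\mp(x)
\ee
in the strip $S=\{|\Re x|<\frac34\}$. The function
\[
b(x)=-\frac{\sin\frac\pi3(x+\frac14)}{\sin\frac\pi3(x+\frac54)}
\]
satisfies $b(x-\frac12)b(x+\frac12)=b(-x)$, so $b(\pm x)$ solves \eqref{e:model}. It tends to $\omega^{\mp1}$ as $\Im x\to\pm\infty$, where $\omega=e^{2\pi i/3}$. It is a M\"obius function of $e^{2\pi ix/3}$, and for real $\xi,s$,
\[
1-|b(\xi+is)|^2=\frac{\sin\frac\pi3\,\cos\frac{2\pi\xi}3}{\sin^2\frac\pi3(\xi+\frac54)+\sinh^2\frac{\pi s}3}.
\]
Hence $b$ maps $S$ conformally onto the unit disc, with $b(-\frac14)=0$, and
\be\label{e:gamma}
|b(x)|\le\gamma=\gamma(L):=\Big(1-\frac{3}{4\cosh^2(\pi L/6)}\Big)^{1/2}\qquad\text{if }|\Re x|\le\tfrac14,\ |\Im x|\le\tfrac L2 .
\ee
Note that $\gamma(L)$ increases with $L$.

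To match the poles of $Y_\pm$ we form the product
\[
B(x)=\lim_{m\to\infty}\prod_{|n|\le m}b\big(\epsilon^n(x-inL)\big).
\]
It is analytic in $|\Re x|<\frac54$, with simple zeros at $-\frac14\epsilon^n+inL$, and is real on the real axis. The pair $B(\pm x)$ solves \eqref{e:model}. Shifting the index gives $B(x+iL)=\omega B(x)$ if $p>0$, and $B(x+iL)=B(-x)$ if $p<0$. Moreover
\be\label{e:B}
|B|=1\ \text{ on }\partial S,\qquad |B(x)|\le\gamma\ \text{ for }|\Re x|\le\tfrac14 .
\ee
Put $t=e^{-2\pi L/3}=|p|^{5/3}$ and
\[
f_n=|b(-\tfrac14\epsilon^n+inL)|^{-2}=
\begin{cases}(1+t^n+t^{2n})/(1-t^n)^2,&\epsilon^n=1,\\ (1+t^n)^2/(1-t^n+t^{2n}),&\epsilon^n=-1.\end{cases}
\]
Then $B'(-\frac14)=-\frac{2\pi}{3\sqrt3}\prod_{n\ge1}f_n^{-1}$, and therefore
\be\label{e:kappa}
\lim_{x\to-1/4}\alpha\big(\lambda(x-\tfrac34)\big)B(x)=\frac\sigma\kappa,\qquad\text{where}\quad
\kappa:=\frac{3\sqrt3}{10}\,\frac{s_2^2\,\theta'(0)}{s_1^3}\prod_{n\ge1}f_n .
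\ee

The argument of \cite{BLM} now gives a dichotomy for all bounded solutions.

\begin{theorem}\label{t:model}
Let $\Psi_\pm$ be bounded and analytic in $S$, satisfy \eqref{e:model} for $|\Re x|<\frac14$, and obey
\[
\overline{\Psi_+(x)}=\Psi_-(-\bar x),\qquad|\Psi_\pm(x+iL)|=|\Psi_{\pm\epsilon}(x)| .
\]
Then either $\Psi_+$ is a constant cube root of unity, or $|\Psi_+(-\frac14)|\le\gamma(L)$.
\end{theorem}

\begin{proof}
We may assume $\Psi_+\not\equiv0$. For $\frac14<\pm\Re x<\frac34$ we have
\be\label{e:quot}
\Psi_+(x)=\Psi_-(x\mp\tfrac12)\big/\Psi_+(x\mp1).
\ee
The right side continues $\Psi_+$ meromorphically across $\partial S$, and there it reads
\[
\Psi_+(\pm\tfrac34+is)=\overline{\Psi_+(\mp\tfrac14+is)}\Big/\Psi_+(\mp\tfrac14+is).
\]
Thus $|\Psi_+|=1$ on $\partial S$, and the Phragm\'en--Lindel\"of principle gives $|\Psi_+|\le1$ in $S$.

Suppose that $\Psi_+$ has no zero in $S$. Since $|\Psi_+|$ has period $2iL$, the function $1/\Psi_+$ is bounded too, and the same principle shows that $\Psi_+$ is a unimodular constant $c$. Equation \eqref{e:model} gives $c^2=\bar c$, so $c^3=1$.

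Suppose instead that $\Psi_+(x_0)=0$ for some $x_0\in S$. If $\pm\Re x_0>\frac14$, then $\Psi_-(x_0\mp\frac12)=0$ by \eqref{e:quot}, and so $\Psi_+(\pm\frac12-\bar x_0)=0$. We may therefore take $|\Re x_0|\le\frac14$. The zero set of $\Psi_+$ is invariant under $x\mapsto x+iL$ if $\epsilon=1$, and under $x\mapsto-\bar x+iL$ if $\epsilon=-1$. So we may also take $|\Im x_0|\le L/2$. Dividing $\Psi_+\circ b^{-1}$ by the Blaschke factor of this zero gives $|\Psi_+(-\frac14)|\le|b(x_0)|$, and \eqref{e:gamma} applies.
\end{proof}

\section{Results for the transfer matrix}\label{s:3}

We now restore the constant term. Given an eigenvalue $\Lambda$ of $K_N$, set
\[
\Phi_\pm(x)=Y_\pm(x)B(\pm x)^N .
\]
These functions are analytic in $|\Re x|<\frac54$, and $\overline{\Phi_+(x)}=\Phi_-(-\bar x)$. By \eqref{e:special}, \eqref{e:Y} and \eqref{e:kappa},
\be\label{e:Phi}
\Phi_+(-\tfrac14)=\frac{\Lambda}{\kappa^N},\qquad\Phi_\pm(x-\tfrac12)\Phi_\pm(x+\tfrac12)=\Phi_\mp(x)+B(\mp x)^N\quad(x\in S).
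\ee
They also satisfy
\be\label{e:Phiper}
\Phi_\pm(x+iL)=\omega^{\pm N}\Phi_\pm(x)\quad(p>0),\qquad\Phi_\pm(x+iL)=\Phi_\mp(x)\quad(p<0).
\ee
The first step is a bound which holds for every eigenvalue, every $N$ and every $p$.

\begin{theorem}\label{t:bound}
We have $|\Phi_\pm|\le(1+\sqrt5)/2$ in $S$.
\end{theorem}

\begin{proof}
In the strip $\frac34\le\Re x\le\frac74$ the functions $Y_\pm$ are analytic and periodic. Let $M$ be the larger of their maximum moduli there; it is attained on the boundary. By \eqref{e:Ysym}, $Y_\pm(\frac74+is)=\overline{Y_\pm(\frac34+is)}$, so \eqref{e:Y} gives
\[
|Y_\pm(\tfrac34+is)|^2=|Y_\pm(\tfrac74+is)|^2=1+Y_\mp(\tfrac54+is).
\]
Hence $M^2\le1+M$. Since $Y_\pm(-\frac34+is)=Y_\mp(\frac74+is)$, it follows from \eqref{e:B} that $|\Phi_\pm|\le M$ on $\partial S$, and hence in $S$.
\end{proof}

We shall twice use the Poisson formula at the centre of a strip. If $v$ is subharmonic and bounded above near $|\Re(x-x_0)|\le\frac12$, then
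\be\label{e:poisson}
2v(x_0)\le\int_{-\infty}^\infty\big(v(x_0-\tfrac12+is)+v(x_0+\tfrac12+is)\big)\frac{ds}{\cosh\pi s}.
\ee
The kernel has mass one, and equality holds for bounded harmonic $v$.

\begin{theorem}\label{t:gap}
Fix $p\ne0$ and $\gamma'\in(\gamma,1)$, and let $N$ be large. Put $d=1$ if $p<0$, $d=3$ if $p>0$ and $3\mid N$, and $d=0$ otherwise. Then $K_N$ has $d$ simple eigenvalues
\[
\Lambda_j=\kappa^N\big(\omega^j+O(\gamma^{N/2})\big),\qquad 0\le j<d,
\]
and all its other eigenvalues have modulus at most $\gamma'\kappa^N$.
\end{theorem}

\begin{proof}
The plan is to separate the spectrum into two groups, uniformly along the interval $J$ of all $p'$ with $p'/p\ge1$ and $|p'|<1$, and then to count the upper group at the far end of $J$.

Fix $\delta\in(0,\frac1{10})$ with $\delta<1-\gamma'$. We claim that for large $N$ and all $p'\in J$, every eigenvalue satisfies one of the following:
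\begin{enumerate}
\item[(i)] $|\Phi_+(-\frac14)|\le\gamma'$;
\item[(ii)] $|\Phi_\pm-\omega^{\pm j}|\le\delta$ in $|\Re x|\le\frac12$, for some $j$ with $0\le j<d$.
\end{enumerate}
Otherwise take a sequence of exceptions with $N\to\infty$. Their parameters $L'$ are at most $L$, so each has an odd multiple in $[L/3,L]$. Along a subsequence these multiples converge to some $L''$, and by Theorem \ref{t:bound} the $\Phi_\pm$ converge locally uniformly in $S$ to some $\Psi_\pm$. By \eqref{e:B}, \eqref{e:Phi} and \eqref{e:Phiper}, Theorem \ref{t:model} applies to $\Psi_\pm$ with parameter $L''$. As (i) fails, $\Psi_\pm\equiv\omega^{\pm j}$ for some $j\in\{0,1,2\}$. Evaluating \eqref{e:Phiper} at $x=0$ shows that $j=0$ if $p<0$, and that eventually $3\mid N$ if $p>0$. Thus $j<d$, and $\Phi_\pm$ has period $2iL'$. The convergence is then uniform in $|\Re x|\le\frac12$, so (ii) eventually holds. This proves the claim.

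In case (ii) put $g_\pm=\log(\omega^{\mp j}\Phi_\pm)$. On $\Re x=0$, equations \eqref{e:Phi} and \eqref{e:B} give
\[
g_\pm(x-\tfrac12)+g_\pm(x+\tfrac12)=g_\mp(x)+O(\gamma^N).
\]
If $M$ is the supremum of $|g_\pm|$ on that line, \eqref{e:poisson} yields $2M\le M+O(\gamma^N)$. The three lines theorem, between $\Re x=-\frac12$ and $\Re x=0$, now gives $g_+(-\frac14)=O(\gamma^{N/2})$.

It remains to count. Fix a large $N$. By the claim and continuity, the number of eigenvalues of $\kappa^{-N}K_N$ within distance $\delta$ of $\omega^j$ is constant on $J$. We find it using Lemma \ref{l:asym}.

As $p'\to-1$ we have $z\to0$ and $\kappa\to1$. So $\kappa^{-N}K_N$ tends to the projection onto the empty row, whose only nonzero eigenvalue is a simple $1$.

As $p'\to1$ we have $z\to\infty$ and $\kappa^3/z\to1$. Two consecutive rows form a zigzag of $2N$ sites in which any three successive sites are mutual neighbours. So they hold at most $2N/3$ particles, with equality only when every third site of the zigzag is occupied. For $3\mid N$, the matrix $\kappa^{-N}K_N$ thus tends to the cyclic permutation of the three non-empty rows of period three, extended by zero. Its nonzero eigenvalues are $1,\omega,\omega^2$, each simple.
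\end{proof}

\begin{corollary}\label{c:pressure}
For $z\ne z_c$ we have $P(z)=\log\kappa$, with $\kappa$ given by \eqref{e:kappa}. The pressure is real analytic except at $z_c$. Near $z_c$ it is the sum of an analytic function and $3|p|^{5/3}+O(|p|^{10/3})$, where $p\sim(z-z_c)/(5\sqrt5z_c)$.
\end{corollary}

\begin{proof}
Let $N\to\infty$ through multiples of three. Then use \eqref{e:mono} and $\log\prod f_n=3t+O(t^2)$.
\end{proof}

\begin{remark}
The formula for $P$ is Baxter's. At $z=1$ it gives $p\approx-0.2359$ and the hard hexagon constant $\kappa\approx1.3955$. Also $-\log\gamma\sim\frac32|p|^{5/6}$ as $p\to0$, so our lower bound on the gap has the exponent $5/6$ found in \cite{BP}.
\end{remark}

To pass to Gibbs measures we must also bound the total contribution of the lower eigenvalues. We do so by reading a partition function along its columns, as in the quantum transfer matrix method \cite{Kl}.

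\begin{lemma}\label{l:HS}
For all $N\ge3$ and $m\ge1$, the Hilbert--Schmidt norm satisfies
\[
\|K_N^m\|_{\rm HS}^2\le4^m\kappa^{2mN}(1+\gamma^{2m})^N .
\]
\end{lemma}

\begin{proof}
Let $\tilde V(u)$ be the transfer matrix on $2m$ sites, with the first $m$ shifts equal to $0$ and the others equal to $3\lambda$. Since $W$ is symmetric in $n_2,n_4$, it follows from \eqref{e:special} that
\[
\|K_N^m\|_{\rm HS}^2=\sigma^{2mN}\Tr\big(V(-\lambda)^mV(2\lambda)^m\big)=\sigma^{2mN}\Tr\tilde V(-\lambda)^N .
\]
The matrix $\tilde V(-\lambda)$ has at most $4^m$ eigenvalues. Let $\tilde\Lambda$ be one of them. Its eigenspace contains a common eigenvector of all the $\tilde V(u)$, and this defines functions $\tilde Y_\pm$ which satisfy \eqref{e:Y} and have period $2iL$. Put
\[
C_\pm(x)=B(\pm x)B\big(\mp(x+\tfrac12)\big),\qquad\tilde\Phi_\pm=\tilde Y_\pm C_\pm^m .
\]
A shift of $u$ by $3\lambda$ adds $\frac12$ to $x$ and exchanges the two signs. The two factors of $C_\pm$ therefore cancel the poles coming from the two groups of sites, and $\tilde\Phi_\pm$ is analytic in $-\frac54<\Re x<\frac34$, with periodic modulus. Since $C_\pm$ solves \eqref{e:model},
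\[
\tilde\Phi_\pm(x-\tfrac12)\tilde\Phi_\pm(x+\tfrac12)=\tilde\Phi_\mp(x)+C_\mp(x)^m .
\]
On the line $\Re x=-\frac14$ we have $|C_\pm|\le\gamma^2$. Let $M$ be the supremum of $|\tilde\Phi_\pm|$ on this line. Applying \eqref{e:poisson} to $\log|\tilde\Phi_\pm|$ gives $M^2\le M+\gamma^{2m}$, so $M\le1+\gamma^{2m}$. Finally \eqref{e:kappa} and $\alpha(\lambda-u)=\alpha(u)$ give $|\tilde\Phi_+(-\frac14)|=|\tilde\Lambda|(\sigma/\kappa)^{2m}$.
\end{proof}

\section{Results for the Gibbs measures}\label{s:4}

In this section $z\ne z_c$ is fixed and $N$ tends to infinity through multiples of three. Thus $d=1$ if $z<z_c$, and $d=3$ if $z>z_c$. Put $A=K_N/\Lambda_0$, a normal matrix of norm one. Let $\psi_j$ be unit eigenvectors for the $\Lambda_j$, with $\psi_0>0$, and let $\Pi$ be the orthogonal projection onto their span. For a function $f$ of $r+1$ consecutive rows set
\[
A[f](a,a')=\sum_{a^0=a,\,a^1,\dots,\,a^r=a'}f(a^0,\dots,a^r)\prod_{i=1}^rA(a^{i-1},a^i).
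\]
Entrywise comparison with $A^r$ gives $\|A[f]\|\le\|f\|_\infty$. The formula $\pi_N(f)=\langle\psi_0,A[f]\psi_0\rangle$ defines a probability measure on the configurations of the cylinder.

We write $H$ for Shannon entropy and $I$ for mutual information. For any probability measure $Q$ on the configurations of a finite graph, and any real function $G$,
\be\label{e:gibbs}
H(Q)+Q(|\eta|)\log z+Q(G)\le\log\sum_\eta z^{|\eta|}e^{G(\eta)}.
\ee
If $\nu$ is a translation invariant Gibbs measure, with density $\rho$ and entropy $h$ per site, then
\be\label{e:var}
h+\rho\log z=P(z).
\ee
Indeed the conditional law in an $n\times n$ box gives equality in \eqref{e:gibbs} with $G=0$, and the boundary affects each term by $O(n)$. Let $\bar\nu$ be the average of $\nu$ over the group of order six generated by the reflections in the three lattice lines through the origin.

A gap on cylinders says nothing about a phase which does not fit on them. Our first task is to show that every phase does fit. We tile a torus with reflected copies of the phase, in the spirit of \cite{BK}, and join them by the device of conditionally independent copies used for Sidorenko's inequality \cite{Sz,CL}.

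\begin{lemma}\label{l:fold}
Let $\nu$ be a translation invariant Gibbs measure, and fix an integer $M\ge1$. There are probability measures $Q$ on the configurations of $\Z_{3k}\times\Z_{3kM}$ such that, as $k\to\infty$,
\be\label{e:fold}
H(Q)+Q(|\eta|)\log z\ge9Mk^2P(z)-o(k).
\ee
Moreover, if $f$ is a local function and $r\mid M$, then the $Q$-expectation of the translate of $f$ by $(x,y)$, averaged over all $(x,y)$ with $r\mid y$, tends to $\bar\nu(f)$.
\end{lemma}

\begin{proof}
For a finite set of sites $E$, write $H(E)$ for the entropy of its marginal under $\nu$. Let $R_j=\{1,\dots,n\}\times\{j\}$, and for a finite set $J\subset\Z$ let $e(J)=\lim_n n^{-1}H(\bigcup_{j\in J}R_j)$. Put $e_0=e(\{0\})$. The sequence $e([0,m])$ is concave with asymptotic slope $h$, so
\be\label{e:conc}
e([0,m])\ge e_0+mh .
\ee

\emph{Step 1: distant rows are almost independent.} The number $\|K_N^m\|^2_{\rm HS}$ is the partition function of two copies of $\Z_N\times[0,m]$ glued along their top and bottom rows. Take $n=N-1$ and leave one column empty. Sample $R_0\cup R_m$ from $\nu$, and fill the two interiors with conditionally independent samples from $\nu$. Apply \eqref{e:gibbs} to this measure and let $N\to\infty$. By \eqref{e:var}, Corollary \ref{c:pressure} and Lemma \ref{l:HS},
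\[
2e([0,m])-e(\{0,m\})\le2mh+\gamma^{2m}.
\]
With \eqref{e:conc} this gives $e(\{0,m\})\ge2e_0-\gamma^{2m}$. Subadditivity of conditional entropy gives
\[
e([-m,m])\le e(\{-m,0,m\})+2\big(e([0,m])-e(\{0,m\})\big).
\]
Combining these inequalities with \eqref{e:conc}, we find $e(\{-m,0,m\})\ge3e_0-2\gamma^{2m}$. Hence
\be\label{e:mi}
I(R_0;R_{-m}\cup R_m)\le2\gamma^{2m}n+o(n).
\ee

Let $D$ be either of the triangles $\{0\le y\le x\le k\}$ and $\{0\le x\le y\le k\}$. Let $X_1,X_2,X_3$ be the configurations on its horizontal, vertical and diagonal sides, corners excluded. After a translation the horizontal side is $R_0$, with $n=k-1$. It is conditionally independent of the exterior of $[0,k]\times[-m,m]$, given the boundary of that box. The boundary consists of $R_{\pm m}$ and $O(m)$ further sites, and the other two sides of $D$ meet the box in $O(m)$ sites. Thus $I(X_1;X_2,X_3)\le2\gamma^{2m}k+o(k)$ by \eqref{e:mi}. Here $m$ is arbitrary, and the same reasoning applies to the rotations of $\nu$. Consequently
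\be\label{e:multi}
\Delta:=\sum_iH(X_i)-H(X_1,X_2,X_3)=o(k).
\ee

\emph{Step 2: choice of a triangle.} The two triangles cover $[0,k]^2$ and meet in the diagonal. By submodularity the sum of their entropies is at least $H([0,k]^2)+H(X_3)$. Concavity in the number of columns, and then \eqref{e:conc}, give
\[
H([0,k]^2)\ge H(X_2)+k\,e([0,k])\ge H(X_2)+ke_0+k^2h .
\]
Since $H(X_1)=ke_0+o(k)$, we may choose $D$ so that
\be\label{e:tri}
2H(D)-\sum_iH(X_i)\ge k^2h-o(k).
\ee

\emph{Step 3: gluing.} Repeated reflection of $D$ in its sides tiles the plane, and the reflection group contains the translations by $3k\Z^2$. The torus is thereby tiled by $18M$ images of $D$, equally many in each of six orientations. Each side of $D$ has $q=9M$ images.

Replace $X_1$ by $q$ copies, conditionally independent given the other variables. Then do the same with $X_2$, and then with $X_3$. Every triple containing one copy of each kind has the law of $(X_1,X_2,X_3)$. Consider the \emph{defect} of a family, meaning the sum of its entropies minus its joint entropy. The defect of $(X,\mathbf Z)$ is $I(X;\mathbf Z)$ plus the defect of $\mathbf Z$, and copying $X$ multiplies only the first term by $q$. So the final family has defect at most $q^3\Delta=o(k)$.

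Place these $3q$ variables on the corresponding sides in the torus, and leave the corners empty. Fill the triangles conditionally independently, using the reflected law of $\nu$ given the three sides. Every pair of neighbours lies in a triangle, so the result is a configuration. Let $Q$ be its law. By \eqref{e:multi} and \eqref{e:tri},
\[
H(Q)\ge9M\sum_iH(X_i)+18M\Big(H(D)-\sum_iH(X_i)\Big)-o(k)\ge9Mk^2h-o(k).
\]
Away from its corners, each triangle carries a reflected marginal of $\nu$. Thus $Q(|\eta|)=9Mk^2\rho+O(1)$, and \eqref{e:fold} follows from \eqref{e:var}. The last assertion holds because each orientation accounts for a fraction $\frac16+O(1/k)$ of the translates in question.
\end{proof}

Let $\tau$ be the vertical shift, oriented so that $g\circ\tau^k$ is the function $g$ moved up by $k$ rows.

\begin{theorem}\label{t:unique}
For $z\ne z_c$ there is exactly one translation invariant Gibbs measure $\mu$. If $f$ and $g$ are local functions of the rows $y\le0$ and $y\ge0$ respectively, then there are numbers $c_j(f,g)$ such that
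\be\label{e:corr}
\Big|\mu(f\cdot g\circ\tau^k)-\mu(f)\mu(g)-\sum_{j=1}^{d-1}c_j(f,g)\,\omega^{jk}\Big|\le\gamma^k\|f\|_\infty\|g\|_\infty\qquad(k\ge0).
\ee
\end{theorem}

\begin{proof}
Any limit point of the measures on large tori is a translation invariant Gibbs measure, so one exists. Let $\nu$ be any such measure. Let $f$ be a real local function of the rows $0,\dots,r$, where $3\nmid r$, and let $F$ be the average of its $N$ horizontal translates.

By Theorem \ref{t:gap}, $1$ is a simple eigenvalue of the normal matrix $A^r$, separated from the rest of the spectrum uniformly in $N$. For small real $\beta$, the Perron eigenvalue of $A[e^{\beta F}]=A^r+\beta A[F]+O(\beta^2)$ lies between $e^{\pm\beta\|f\|_\infty}$. It is therefore the perturbation of this simple eigenvalue, and equals $\exp(\beta\pi_N(f)+O(\beta^2))$, uniformly in $N$.

Take $N=3k$, $M$ a multiple of $r$, and $n=NM/r$. Apply \eqref{e:gibbs} to the measure of Lemma \ref{l:fold}, with $G=\beta\sum_{i<n}F\circ\tau^{ir}$. Since $NM\log\Lambda_0=9Mk^2P(z)+o(1)$, we get
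\[
n\beta\,\bar\nu(f)-o(N)\le\log\Tr A[e^{\beta F}]^n\le N\log2+n\big(\beta\pi_N(f)+O(\beta^2)\big).
\]
Divide by $n|\beta|$, and let $N\to\infty$, then $M\to\infty$, and then $\beta\to0$ from either side. It follows that $\pi_N(f)\to\bar\nu(f)$. In particular $\mu:=\bar\nu$ does not depend on $\nu$.

Next, for $f,g$ as in the statement, $\pi_N(f\cdot g\circ\tau^k)=\langle\psi_0,A[f]A^kA[g]\psi_0\rangle$. Expand $A^k$ using Theorem \ref{t:gap}. Pass to a subsequence along which the $d$ leading coefficients converge, and let $\gamma'\downarrow\gamma$. This gives \eqref{e:corr}. Averaging \eqref{e:corr} over $k$ shows that $\mu$ is ergodic under $\tau$. As $\nu\le6\mu$ and $\nu$ is $\tau$-invariant, $\nu=\mu$.
\end{proof}

For $z>z_c$ we still have to show that the eigenvalues $\Lambda_1,\Lambda_2$ are visible to local functions in infinite volume. This is the substance of the last proof.

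\begin{theorem}\label{t:final}
Let $z_c=(11+5\sqrt5)/2$.
\begin{enumerate}
\item[(a)] If $0<z<z_c$, then $\mu$ is the only periodic Gibbs measure. Its correlations decay exponentially, as in \eqref{e:corr} with $d=1$.
\item[(b)] If $z>z_c$, then the periodic Gibbs measures are precisely the convex combinations of three mutually singular measures $\mu_0,\mu_1,\mu_2$. Translation by $(x,y)$ takes $\mu_j$ to $\mu_{j+x+y}$, with indices modulo $3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal J$ be the $\sigma$-field of $\tau^d$-invariant events. By \eqref{e:corr} and density, $g\circ\tau^{dk}$ converges weakly in $L^2(\mu)$ for every $g\in L^2(\mu)$. By the mean ergodic theorem the limit is $\mu(g\,|\,\mathcal J)$. So a function invariant under a positive power of $\tau$ is $\mathcal J$-measurable.

If $\nu$ is a periodic Gibbs measure, the average of its finitely many translates is $\mu$. Hence $\nu$ has a density with respect to $\mu$, and this density is $\mathcal J$-measurable. For $d=1$ the field $\mathcal J$ is trivial, and (a) follows.

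Let $d=3$. Since $\mu$ is $\tau$-ergodic, $\mathcal J$ is either trivial or has three atoms, permuted cyclically by $\tau$. Suppose the latter. Up to null sets the atoms are tail events, so conditioning $\mu$ on them gives Gibbs measures $\mu_j$ \cite[Chapters 7 and 14]{Ge}. Translations commute with $\tau$, so they act on the atoms through a homomorphism $\Z^2\to\Z_3$. By uniqueness $\mu$ has all the symmetries of the lattice, so each of the translations $(1,0)$, $(0,1)$, $(1,1)$ is ergodic and acts non-trivially. Up to sign the homomorphism is then $x+y$, and (b) follows.

It remains to exclude that $d=3$ and $\mathcal J$ is trivial. In that case the $c_j$ all vanish. By symmetry, for local functions $f,g$ lying on opposite sides of a band of $k$ columns,
\be\label{e:mix}
|\mu(fg)-\mu(f)\mu(g)|\le\gamma^k\|f\|_\infty\|g\|_\infty .
\ee
Give the rows the law $\psi_0^2$, with expectation $\mathbb E$, and consider $\chi=\psi_1/\psi_0$. We shall show that $\chi$ has variance one, that it is insensitive to changes in a small fraction of the row, and that \eqref{e:mix} splits the row into nearly independent blocks. These three facts are incompatible.

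\emph{Step 1: the size of $\chi$.} Orthonormality gives $\mathbb E\chi=0$ and $\mathbb E|\chi|^2=1$. We have $\langle|\psi_j|,A|\psi_j|\rangle\ge|\Lambda_j/\Lambda_0|\to1$, while the real parts of the eigenvalues of $A$ other than $1$ stay away from $1$. Therefore
\be\label{e:abs}
\big\||\psi_j|-\psi_0\big\|\to0\qquad(j=1,2).
\ee
Thus $\mathbb E(|\chi|-1)^2\to0$, and $|\chi|^2$ is uniformly integrable.

\emph{Step 2: stability of $\chi$.} The Markov kernel $\mathsf P(a,c)=A^2(a,c)\psi_0(c)/\psi_0(a)$ preserves $\psi_0^2$, and $\mathsf P\chi=w\chi$ with $w=(\Lambda_1/\Lambda_0)^2$. Hence
\[
v(a):=\sum_c\mathsf P(a,c)|\chi(c)-w\chi(a)|^2\qquad\text{satisfies}\qquad\mathbb Ev=1-|w|^2=O(\gamma^{N/2}).
\]
So the set $\mathcal G=\{v\le\gamma^{N/4}\}$ has probability $1-o(1)$.

Suppose that $a,a'$ differ at $n$ sites. Deleting from the middle row the particles next to these sites gives $A^2(a,c)\le C^nA^2(a',c)$, with $C=C(z)>1$. The same bound passes to $\psi_0=A^2\psi_0$, and so $\mathsf P(a,c)\le C^{2n}\mathsf P(a',c)$. Fix $\delta>0$ with $C^{2\delta}\gamma^{1/4}<1$. If $a,a'\in\mathcal G$ differ at no more than $\delta N$ sites, then
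\be\label{e:stable}
|w|^2|\chi(a)-\chi(a')|^2\le2v(a)+2C^{2\delta N}v(a')=o(1),
\ee
uniformly in $a,a'$.

\emph{Step 3: comparison with the torus.} Write $\|\cdot\|_1$ for the trace norm. Lemma \ref{l:HS} with $m=\lfloor\sqrt N\rfloor$ gives $\|A^{2m}\|_1=O(4^{\sqrt N})$. Together with Theorem \ref{t:gap}, this shows that for each $\delta'>0$ there is $c>0$ such that
\be\label{e:trace}
\|A^k(I-\Pi)\|_1+\|A^{k+3}-A^k\|_1=O(e^{-cN})\qquad(\delta'N/2\le k\le2N).
\ee
Let $\mu_{N,N'}$ be the hard-core measure on $\Z_N\times\Z_{N'}$. For a function $f$ of $r+1$ rows, $\mu_{N,N'}(f)=\Tr(A[f]A^{N'-r})/\Tr A^{N'}$. Also $\Tr A^N\to3$. By \eqref{e:trace} and \eqref{e:abs}, the law of one row under $\mu_{N,N}$ is within $o(1)$ of $\psi_0^2$ in total variation.

Now let $|f|\le1$ be supported in $[0,(1-\delta')N]^2$. By \eqref{e:trace}, used first for rows and then for columns, $\mu_{N,N}(f)$, $\mu_{N,N+3}(f)$ and $\mu_{N+3,N+3}(f)$ differ by $O(e^{-cN})$. We may repeat this with $N+3,N+6,\dots$ and sum the errors. The torus measures converge to $\mu$ by Theorem \ref{t:unique}. Hence, uniformly in such $f$,
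\be\label{e:torus}
\mu_{N,N}(f)=\mu(f)+o(1).
\ee

\emph{Step 4: independence of blocks.} Cut a row into $m$ blocks alternating with $m$ gaps. We arrange that each block has length at most $\delta N/2$, that the gaps have total length at most $\delta N/2$, and that each gap has length at least $\delta'N$. Here $m$ and $\delta'>0$ depend only on $\delta$. Let $U_1,\dots,U_m$ be the contents of the blocks.

Fix $i<m$, and regard the joint law of $\xi=(U_1,\dots,U_i)$ and $\xi'=U_{i+1}$ under $\mu_{N,N}$ as a matrix. Transferring from column to column, we can write it as
\[
\Gamma(\xi,\xi')=\Tr\big(A[1_\xi]A^kA[1_{\xi'}]A^{k'}\big)\big/\Tr A^N,\qquad k,k'\ge\delta'N .
\]
For unit vectors $\phi,\phi'$, the bound $\|A[f]\|\le\|f\|_\infty$ gives $\sum_\xi|\langle\phi,A[1_\xi]\phi'\rangle|\le1$. Using singular value decompositions we deduce that, for any matrices $R,R'$,
\[
\sum_{\xi,\xi'}\big|\Tr(A[1_\xi]RA[1_{\xi'}]R')\big|\le\|R\|_1\|R'\|_1 .
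\]
By \eqref{e:trace}, replacing $A^k,A^{k'}$ by $A^k\Pi,A^{k'}\Pi$ thus changes $\Gamma$ by $o(1)$ in $\ell^1$. The new matrix has rank at most $9$. Subtract from it the product of the marginals of $\Gamma$, and call the result $E$. Then $E$ has rank at most $10$. By \eqref{e:mix} and \eqref{e:torus}, $\sum E(\xi,\xi')f(\xi)g(\xi')=o(1)$ uniformly in $|f|,|g|\le1$.

By Auerbach's lemma, the column space of $E$ has a basis of unit vectors $\phi_l\in\ell^1$ whose dual functionals are given by unit vectors $g_l\in\ell^\infty$. Then $E=\sum_l\phi_l\,(g_l^{\mathsf T}E)$, and each of these at most ten terms has $\ell^1$ norm $o(1)$. So $\xi$ and $\xi'$ are asymptotically independent in total variation. By induction on $i$, the law of $(U_1,\dots,U_m)$ is within $o(1)$ of a product measure. By Step 3 the same holds under $\psi_0^2$.

\emph{Step 5: the contradiction.} Let $a,a'$ be independent rows of law $\psi_0^2$. Pass from the block contents of $a$ to those of $a'$ by changing one block at a time. By Step 4, each of the $m+1$ vectors so obtained has a law within $o(1)$ of that of $(U_1,\dots,U_m)$. With probability $1-o(1)$, therefore, all of them are block contents of rows in $\mathcal G$, the first row being $a$ and the last $a'$. Successive rows differ only in one block and in the gaps. By \eqref{e:stable}, $\chi(a)-\chi(a')\to0$ in probability, and hence in $L^2$ by uniform integrability. But $\mathbb E|\chi(a)-\chi(a')|^2=2$ by Step 1. So $\mathcal J$ is not trivial.
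\end{proof}

\appendix
\section{Appendix: Asymptotics at extreme activities}\label{a:asym}

The count in Theorem \ref{t:gap} used the following limits.

\begin{lemma}\label{l:asym}
As $p\to-1$ we have $z\to0$ and $\kappa\to1$. As $p\to1$ we have $z\to\infty$ and $\kappa^3/z\to1$.
\end{lemma}

\begin{proof}
Put $|p|=e^{-\delta}$, so that $t=e^{-5\delta/3}$. Let $\beta(a)=a^2-a+\frac16$ and
\[
G(a,\delta)=\sum_{n\ge1}\log(1-2e^{-n\delta}\cos2\pi a+e^{-2n\delta}).
\]
As $\delta\to0$, the Euler--Maclaurin formula for $0<a<1$, and the transformation law of Dedekind's function for $a=0$, give
\[
G(a,\delta)=-\frac{2\pi^2}\delta\beta(a)-\log(2\sin\pi a)+o(1),\qquad G(0,\delta)=-\frac{2\pi^2}\delta\beta(0)+\log\frac{2\pi}\delta+o(1).
\]
For $0<a<1$, the sum over odd $n$ alone is $G(a,\delta)-G(a,2\delta)=-\pi^2\beta(a)/\delta+o(1)$.

For $p>0$ we have $\log\theta(\pi a)=\log\sin\pi a+G(a,\delta)$ and $\log\theta'(0)=G(0,\delta)$. For $p<0$ the odd terms have $a+\frac12$ in place of $a$. The numerator and denominator of $f_n$ correspond to $a=\frac13,0$ if $\epsilon^n=1$, and to $a=\frac12,\frac16$ otherwise. Up to $o(1)$ we obtain
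\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|ccc}
&\log z&\log\big(s_2^2\theta'(0)/s_1^3\big)&\log\prod f_n\\ \hline
p\to1&\frac{4\pi^2}{5\delta}&\log\frac{4\pi}\delta&\frac{4\pi^2}{15\delta}-\log\frac{6\sqrt3\pi}{5\delta}\\
p\to-1&-\frac{\pi^2}{5\delta}&-\frac{\pi^2}{5\delta}+\log\frac{2\pi}\delta&\frac{\pi^2}{5\delta}-\log\frac{3\sqrt3\pi}{5\delta}
\end{array}
\]
Substitution in \eqref{e:kappa} gives $\log\kappa=\frac{4\pi^2}{15\delta}+o(1)$ in the first case, and $\log\kappa=o(1)$ in the second.
\end{proof}

\section{Appendix: The functional equation with shifts}\label{a:fe}

Equation \eqref{e:BP} is due to Baxter and Pearce \cite{BP}. Since Lemma \ref{l:HS} needs it with unequal shifts, we include the verification, which involves only one column of faces at a time. The three-term identity for theta functions gives
\be\label{e:theta}
s_1^2[2][3]=s_2^2[1][4]+s_1s_2[0]^2 .
\ee
The entry of $V(u)V(u+\lambda)$ between rows $a$ and $c$ is $\Tr\prod_jM(a_jc_j,a_{j+1}c_{j+1})$, where the $j$th factor is evaluated at $u+u_j$, and
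\[
M(ac,a'c')_{n,n'}=W(a,a',n',n\,|\,u)\,W(n,n',c',c\,|\,u+\lambda).
\]
The index $n$ takes the values $0,1$ when $ac=00$, and only the value $0$ otherwise. So the pair $00$ carries the space $\C^2$, and the other pairs carry $\C$. Put
\[
q_1=\frac{[1][4]}{s_1^2},\qquad q_2=\frac{[0]^2}{s_1s_2},\qquad\zeta=-\frac{[0]}{s_1},\qquad v=\begin{pmatrix}1\\-\sqrt\sigma\end{pmatrix},\qquad\ell=(\sqrt\sigma,\ 1).
\]
Then $\ell v=0$, and by \eqref{e:theta},
\[
M(00,00)=\begin{pmatrix}q_1+q_2&q_1/\sqrt\sigma\\-q_2\sqrt\sigma&0\end{pmatrix}.
\]
Write $W''$ for the weights at $u+3\lambda$. Direct substitution gives
\begin{align*}
M(00,00)v&=\zeta W''(0,0,0,0)v,\\
M(00,10)&=-\sigma^{-1}\zeta W''(0,1,0,0)v,&M(00,01)&=-\sigma^{-1}\zeta W''(0,0,1,0)v,\\
M(10,00)v&=-\sigma\zeta W''(1,0,0,0),&M(01,00)v&=-\sigma\zeta W''(0,0,0,1),\\
M(10,01)&=\zeta W''(1,0,1,0),&M(01,10)&=\zeta W''(0,1,0,1),
\end{align*}
where the third line uses \eqref{e:theta} at $u\pm\lambda$. In the same way,
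\[
\ell M(00,00)=q_1\ell,\qquad M(11,00)=\sigma^{-1}q_1\ell,\qquad\ell M(00,11)=\sigma q_1 .
\]
No other combinations of pairs occur.

These formulas show that the matrices $M$ preserve the family of subspaces $\C v$, $\C$, $\C$, $\{0\}$ attached to $00$, $10$, $01$, $11$. The trace is thus the sum of the traces on these subspaces and on the quotients. In both, the factors $(\pm\sigma)^{\pm1}$ cancel around the row. The quotients contribute only when $a=c$. Hence
\[
V(u)V(u+\lambda)=\prod_jq_1(u+u_j)\,I+\prod_j\zeta(u+u_j)\,V(u+3\lambda).
\]
Since $\alpha(u)\alpha(u+\lambda)=1/q_1$ and $\alpha(u+3\lambda)=\zeta/q_1$, this is \eqref{e:BP}.

\end{document}
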